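\documentclass[a4paper,10pt,reqno]{article}
\usepackage{amssymb,amsmath,amsthm}

\newtheorem{thm}{Theorem}
\newtheorem{lem}{Lemma}[section]
\newtheorem{prop}[lem]{Proposition}
\newtheorem{rem}{Remark}

\newcommand{\R}{\mathbb{R}}
\newcommand{\C}{\mathbb{C}}
\newcommand{\HH}{\mathbb{H}}
\newcommand{\DD}{\mathbb{D}}
\newcommand{\Mc}{\mathbb{M}^{4}(c)}
\newcommand{\nablat}{\widetilde{\nabla}}
\newcommand{\la}{\langle}
\newcommand{\ra}{\rangle}
\newcommand{\Ind}{\operatorname{Ind}}
\newcommand{\pre}{\operatorname{Re}}

\title{Spinors and Stable Minimal Surfaces in 4-dimensional Space Forms}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We prove that every complete stable minimal surface immersed in $\R^4$ is a holomorphic curve for some orthogonal complex structure. Nothing is assumed about the topology, the orientability, the conformal type or the area growth; the oriented parabolic case is a theorem of M. Micallef. The statement fails in $\R^5$, even for embedded discs. We also obtain a sharp lower bound for the Morse index, characterize the surfaces of finite topology and finite index in $\R^4$, and show that $S^4$ contains no complete stable minimal surface.
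\end{abstract}
{\it keywords:} Dirac Operator, Stable Minimal Surfaces, Holomorphic Curves, Morse Index.

\section{Introduction}
In the language of spin geometry, the Weierstrass data of a minimal surface form a solution of the Dirac equation
$$D\varphi=0.$$
This was given an invariant form by T. Friedrich \cite{Fr} in $\R^3$, and by P. Bayard, M.-A. Lawn and J. Roth \cite{BLR} in the four-dimensional space forms, where $D$ is twisted by the spinor bundle of the normal bundle. We use this operator to answer a global question: which complete minimal surfaces of $\R^4$ are stable?

In $\R^3$ only the planes are. This is due to M. do Carmo and C.K. Peng \cite{CP}, D. Fischer-Colbrie and R. Schoen \cite{FCS} and A.V. Pogorelov \cite{Po} for orientable surfaces, and to A. Ros \cite{Ros} in general. In $\R^4$ every holomorphic curve minimizes area. M. Micallef \cite{Mi} proved in 1984 that, conversely, an oriented stable minimal surface of $\R^4$ is holomorphic if it is \emph{parabolic}. This covers entire graphs and complete oriented surfaces of finite total curvature or of quadratic area growth (see also \cite{EFM}). To our knowledge, the case of an arbitrary complete surface has remained open since then. The arguments used for orientable surfaces in $\R^3$ do not apply: the Jacobi operator is now a system, so there is no positive Jacobi function with which to pass to the universal cover. In higher codimension, holomorphicity is known for some classes of parabolic surfaces of low genus \cite{Mi,FS,ST}, and there are counterexamples of positive genus in large dimension \cite{AMP}.

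Our main result, Theorem \ref{thm1}, is that \emph{every complete stable minimal surface in $\R^4$ is holomorphic}; in particular it is orientable. It follows from an inequality between the Morse index and the multiplicity of a point (Theorem \ref{thm2}). We then extend to $\R^4$, for surfaces of finite topology, the characterization of finite index found by Fischer-Colbrie \cite{FC} (Theorem \ref{thm3}), and we treat the sphere $S^4$ (Theorem \ref{thm4}). Finally we construct a counterexample in $\R^5$ (Theorem \ref{thm5}). Thus completeness and stability force a minimal surface of $\R^n$ to be holomorphic exactly when $n\leq4$.

Summing the second variation over a family of vector fields is a classical device \cite{Si,LS,Mi}, and Ros \cite{Ros} built such fields from $L^2$ harmonic forms. Here they are built from spinors. We obtain two identities, one for $\int|D\psi|^2$ and one for $\int|F|^2|D\psi|^2$, where $F$ is the immersion. On a stable non-holomorphic surface, the second identity produces a non-constant harmonic spinor, by duality with a singular weight as in H\"ormander's method \cite{Ho}. The first identity shows that this spinor cannot exist.

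\section{Preliminaries}
We denote by $\Mc$ the space $\R^4$ if $c=0$ and the unit sphere $S^4$ if $c=1$. Throughout, $M$ is a connected surface without boundary, orientable or not, and $F:M\to\Mc$ is a minimal immersion. Integrals and the $L^2$ norm $\|\cdot\|$ refer to the induced area measure. We write $(e_1,e_2)$ for a local orthonormal frame of $TM$. On a function, a vector field or a spinor field, a lower index $i\in\{1,2\}$ denotes the ambient covariant derivative in the direction $e_i$.

\subsection{The second variation of area}
For a pair $y=(y_1,y_2)$ of ambient vectors at a point of $M$, set
$$h(y)=\big(\la y_1,e_1\ra-\la y_2,e_2\ra,\ \la y_1,e_2\ra+\la y_2,e_1\ra\big)\in\R^2.$$
Let $Y=Y^T+Y^\perp$ be a compactly supported vector field along $F$. The second variation of area in the direction $Y$ is the integral of
$$\sum_i|(Y_i)^\perp|^2+\Big(\sum_i\la Y_i,e_i\ra\Big)^2-\sum_{i,j}\la Y_i,e_j\ra\la Y_j,e_i\ra-c\big(2|Y|^2-|Y^T|^2\big).$$
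Expanding, we find (compare \cite{EM})
\begin{equation}\label{Q}
Q(Y)=\int_M|Y_1|^2+|Y_2|^2-|h(Y_1,Y_2)|^2-c\big(2|Y|^2-|Y^T|^2\big).
\end{equation}
This formula is valid in any codimension. We write $Q(Y,Z)$ for the associated symmetric bilinear form. Since $F$ is minimal, tangent fields belong to its kernel, and $Q(Y)=Q(Y^\perp)$. The \emph{index} $\Ind(F)$ is the supremum of the dimensions of the spaces of compactly supported fields on which $Q$ is negative definite. The immersion is \emph{stable} if $\Ind(F)=0$.

\subsection{The spinor bundle}
Let $\Sigma=\Sigma^+\oplus\Sigma^-$ be the spinor bundle of $\Mc$ restricted to $M$, and $\nablat$ its connection. In a spin frame, vectors and half-spinors are represented by quaternions. An element $(p,q)$ of $Spin(4)=S^3\times S^3$ acts on a vector $v$, on $\varphi\in\Sigma^+$ and on $\psi\in\Sigma^-$ by
$$v\mapsto pv\bar q,\qquad\varphi\mapsto p\varphi,\qquad\psi\mapsto q\psi,$$
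and the Clifford product is $v\cdot\psi=v\psi$, $v\cdot\varphi=-\bar v\varphi$. Hence, for every $a\in\HH$, the product $\varphi a\bar\psi$ is a well-defined vector, and it obeys the Leibniz rule. All scalar products are real: $\la u,v\ra=\pre(\bar uv)$. The symbol $\sum_a$ stands for the sum over the standard basis of $\HH$. We recall that
\begin{equation}\label{trace}
\la uaw,v\ra=\la a,\bar uv\bar w\ra\qquad\text{and}\qquad\sum_a\la a,uaw\ra=4\pre u\,\pre w.
\end{equation}

The Dirac operator is
$$D=e_1\cdot\nablat_{e_1}+e_2\cdot\nablat_{e_2}.$$
It is elliptic and exchanges $\Sigma^+$ and $\Sigma^-$. Since the mean curvature vanishes, the tangent field dual to $v\mapsto\la v\cdot\psi,\varphi\ra$ has divergence $\la D\psi,\varphi\ra-\la\psi,D\varphi\ra$. Thus $D$ is formally self-adjoint. For the same reason, the spinorial Gauss formula identifies $D$ locally with the twisted Dirac operator of \cite{BLR}. The definition above requires no orientation of $M$. A spinor field in the kernel of $D$ is called \emph{harmonic}. Reversing the orientation of $\Mc$ exchanges $\Sigma^+$ and $\Sigma^-$ and changes neither $D$ nor $Q$, so every statement below also holds with the two signs exchanged.

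If $c=0$ we use a constant spin frame. Then $F$ and the half-spinor fields are maps $M\to\HH$, and constant spinors are harmonic.

We shall use three particular sections $\varphi$ of $\Sigma^+$. With $\rho=|\varphi|^2$, each of them satisfies
\begin{equation}\label{twistor}
\varphi_i=e_i\,\theta\qquad\text{and}\qquad8|\theta|^2-2\Delta\rho=2c\rho
\end{equation}
for some $\theta\in\Gamma(\Sigma^-)$.
\begin{enumerate}
\item For $c=0$: $\varphi=1$ and $\theta=0$.
\item For $c=0$: $\varphi=F$ and $\theta=1$. Here $\Delta\rho=4$.
\item For $c=1$: $\varphi=\Phi^+$ and $\theta=\frac12\Phi^-$, where $\Phi$ is a Killing spinor of $S^4$, that is, $\nablat_v\Phi=\frac12v\cdot\Phi$. Along a unit speed geodesic of $S^4$ one has $\rho''=\frac12(|\Phi^-|^2-\rho)$, hence $\Delta\rho=|\Phi^-|^2-\rho$ on $M$.
\end{enumerate}

\subsection{Minimal surfaces in $\R^4$}\label{secgauss}
Let $c=0$. The two components of the Gauss map (see \cite{BFLPP}) are the unit imaginary quaternions
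$$N=e_2\bar e_1\qquad\text{and}\qquad R=\bar e_1e_2.$$
They depend only on the local orientation and change sign with it. We have
$$Ne_1=e_1R=e_2\qquad\text{and}\qquad Ne_2=e_2R=-e_1.$$
The map $v\mapsto NvR$ is an orthogonal involution, equal to $-1$ on $TM$ and trace-free by \eqref{trace}. Therefore
\begin{equation}\label{reflection}
NvR=v-2v^T.
\end{equation}
In oriented conformal coordinates, $F_y=NF_x=F_xR$ and $F_x=-NF_y=-F_yR$. So $F_{xx}+F_{yy}=0$ gives
\begin{equation}\label{CR}
N_2=N_1N\qquad\text{and}\qquad R_2=RR_1.
\end{equation}
Thus $N$ and $R$ are holomorphic maps into suitably oriented $2$-spheres.

We say that $F$ is \emph{holomorphic} if its tangent planes are invariant under a constant orthogonal complex structure of $\R^4$. This is the case if $dN$ or $dR$ vanishes identically, the complex structure being left multiplication by $N$ or right multiplication by $R$. Hence, if $F$ is not holomorphic, then
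$$M'=\{p\in M:\ dN_p\neq0\text{ and }dR_p\neq0\}$$
is the complement of a closed discrete set. For $\varphi=1$ or $\varphi=F$, the same is true of
$$M_\varphi=M'\setminus\varphi^{-1}(0),$$
which is therefore connected and dense.

If $M$ is complete, let $\Omega_r$ be the intrinsic ball of radius $r\geq1$ about a fixed point. We choose smooth functions $\zeta_r:M\to[0,1]$, equal to $1$ on $\Omega_r$, supported in $\Omega_{3r}$, and with $|\nabla\zeta_r|\leq1/r$. Since $F$ is $1$-Lipschitz, there is a constant $C$ independent of $r$ such that
\begin{equation}\label{cutoff}
|\nabla\zeta_r|^2\leq\frac{C}{1+|F|^2}.
\end{equation}

\begin{lem}\label{lemarea}
If $M$ is complete, then $\int_M(1+|F|^2)^{-1}=\infty$.
\end{lem}
\begin{proof}
The function $u=\frac12\log(1+|F|^2)$ satisfies $|\nabla u|^2\leq(1+|F|^2)^{-1}$ and
$$\Delta u=\frac{2}{1+|F|^2}-\frac{2|F^T|^2}{(1+|F|^2)^2}>0.$$
So, for all $r\geq1$,
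$$0<\int_{\Omega_1}\Delta u\leq\int_M\zeta_r\Delta u=-\int_M\la\nabla\zeta_r,\nabla u\ra\leq\sqrt C\int_{M\setminus\Omega_r}\frac1{1+|F|^2}.$$
The last term would tend to $0$ if the integral over $M$ were finite.
\end{proof}

\section{Main result}
\begin{thm}\label{thm1}
Let $F:M\to\R^4$ be a complete minimal immersion of a connected surface. The following statements are equivalent:
\begin{enumerate}
\item $F$ is stable.
\item $F$ is holomorphic for some orthogonal complex structure of $\R^4$.
\item $M$ is orientable, and every compact domain of $M$ has least area among the oriented surfaces with the same boundary.
\end{enumerate}
\end{thm}
Statement 2 implies statement 3 by Wirtinger's inequality, and 3 clearly implies 1. That 1 implies 2 is the case $m=1$ of the next theorem.

\begin{thm}\label{thm2}
Let $F:M\to\R^4$ be a complete minimal immersion of a connected surface, which is not holomorphic. If $F$ takes the same value at $m$ distinct points, then
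$$\Ind(F)\geq\frac m2.$$
\end{thm}

\begin{rem}
A minimal surface of $\R^3$ has the same index in $\R^3$ and in $\R^4$, and it is holomorphic only if it is planar. So Theorem \ref{thm1} contains the results of \cite{CP,FCS,Po,Ros} quoted above, which are not used in the proof. Equality holds in Theorem \ref{thm2} for Enneper's surface, which has index one and has double points.
\end{rem}

The second variation and the Dirac operator are related as follows.

\begin{prop}\label{propsum}
Let $F:M\to\Mc$ be a minimal immersion and let $\varphi\in\Gamma(\Sigma^+)$ satisfy \eqref{twistor}. For every compactly supported $\psi\in\Gamma(\Sigma^-)$,
\begin{equation}\label{sum}
\sum_aQ(\varphi a\bar\psi)=2\int_M|\varphi|^2\big(|D\psi|^2-2c|\psi|^2\big).
\end{equation}
\end{prop}
\begin{proof}
Set $Y^a=\varphi a\bar\psi$, so that
$$Y^a_i=e_i\theta a\bar\psi+\varphi a\bar\psi_i.$$
By \eqref{trace},
$$\sum_a\la\varphi_ia\bar\psi,\varphi a\bar\psi_i\ra=4\la\varphi_i,\varphi\ra\la\psi_i,\psi\ra=\rho_i\,(|\psi|^2)_i,$$
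and therefore
\begin{equation}\label{sum1}
\sum_{a,i}|Y^a_i|^2=8|\theta|^2|\psi|^2+4\rho|\nablat\psi|^2+2\la\nabla\rho,\nabla|\psi|^2\ra.
\end{equation}
For any $b\in\HH$ we have $\la e_ib,e_j\ra+\la e_jb,e_i\ra=2\delta_{ij}\pre b$, hence
\begin{equation}\label{hzero}
h(e_1b,e_2b)=0.
\end{equation}
So only the second term of $Y^a_i$ contributes to $h$. As $\la\varphi a\bar\psi_i,e_j\ra=\la a,\bar\varphi e_j\psi_i\ra$, we get
$$\sum_a|h(Y^a_1,Y^a_2)|^2=\rho\,|e_1\psi_1-e_2\psi_2|^2+\rho\,|e_2\psi_1+e_1\psi_2|^2.$$
The two terms are equal, because $e_2\bar e_1(e_1\psi_1-e_2\psi_2)=e_2\psi_1+e_1\psi_2$. Since $D\psi=e_1\psi_1+e_2\psi_2$, the parallelogram law gives
\begin{equation}\label{sum2}
\sum_a|h(Y^a_1,Y^a_2)|^2=4\rho|\nablat\psi|^2-2\rho|D\psi|^2.
\end{equation}
Finally, the four vectors $Y^a$ are orthogonal and have length $|\varphi||\psi|$, so
\begin{equation}\label{sum3}
\sum_a\big(2|Y^a|^2-|(Y^a)^T|^2\big)=6\rho|\psi|^2.
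\end{equation}
We insert \eqref{sum1}, \eqref{sum2} and \eqref{sum3} in \eqref{Q} and integrate by parts:
$$\sum_aQ(Y^a)=\int_M2\rho|D\psi|^2+\big(8|\theta|^2-2\Delta\rho-6c\rho\big)|\psi|^2.$$
The result follows from \eqref{twistor}.
\end{proof}

The next lemma says that, on a non-holomorphic surface, the derivative of $\psi$ can be recovered from $D\psi$ and from the Jacobi operator applied to the fields $\varphi a\bar\psi$. It is proved in Section \ref{secpf}.

\begin{lem}\label{lemkey}
Let $F:M\to\R^4$ be minimal and not holomorphic, and let $\varphi=1$ or $\varphi=F$. Let $\alpha$ be a smooth $\HH$-valued $1$-form with compact support in $M_\varphi$. There exist four compactly supported vector fields $Z^a$ and a constant $C$ such that
$$\Big|\int_M\la d\psi,\alpha\ra-\sum_aQ(\varphi a\bar\psi,Z^a)\Big|\leq C\,\big\||\varphi|D\psi\big\|$$
for every compactly supported $\psi\in\Gamma(\Sigma^-)$.
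\end{lem}

Let $\mathcal E_\varphi$ be the space of smooth sections $f$ of $\Sigma^-$ with compact support in $M_\varphi$ and $\int_Mf=0$. Let
$$\mathcal H=\Big\{\mu\in\Gamma(\Sigma^+):\ D\mu=0,\ \int_M\frac{|\mu|^2}{1+|F|^2}<\infty\Big\}.$$
All dimensions are taken over $\R$.

\begin{prop}\label{propdual}
Let $F:M\to\R^4$ be complete, minimal, not holomorphic, and of finite index $I$.
\begin{enumerate}
\item Let $\varphi=1$ or $\varphi=F$. For all $f$ in a subspace of $\mathcal E_\varphi$ of codimension at most $4I$, there is a smooth $\mu\in\Gamma(\Sigma^+)$ such that
$$D\mu=f\qquad\text{and}\qquad\int_M\frac{|\mu|^2}{|\varphi|^2}<\infty.$$
\item $\dim\mathcal H\leq4I$.
\end{enumerate}
\end{prop}
\begin{proof}
Let $\mathcal V$ be an $I$-dimensional space of compactly supported fields on which $Q$ is negative definite, and let $\mathcal V^\perp$ be its $Q$-orthogonal complement among compactly supported fields. Then $Q\geq0$ on $\mathcal V^\perp$. Consider the $4I$ linear conditions
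\begin{equation}\label{cond}
Q(\varphi a\bar\psi,V)=0\qquad\text{for all }a\in\HH,\ V\in\mathcal V.
\end{equation}
They make sense for any smooth $\psi$ and involve only its restriction to a fixed compact set. They are void if $F$ is stable. Let $\mathcal K$ be the space of compactly supported $\psi\in\Gamma(\Sigma^-)$ satisfying them.

If $\psi\in\mathcal K$, the four fields $\varphi a\bar\psi$ lie in $\mathcal V^\perp$, so \eqref{sum} gives
$$0\leq Q(\varphi a\bar\psi)\leq2\big\||\varphi|D\psi\big\|^2.$$
Moreover, if $Z'$ is the component in $\mathcal V^\perp$ of a compactly supported field $Z$, the Cauchy--Schwarz inequality gives
$$Q(\varphi a\bar\psi,Z)^2=Q(\varphi a\bar\psi,Z')^2\leq Q(\varphi a\bar\psi)\,Q(Z').$$
By Lemma \ref{lemkey}, for each $\alpha$ with compact support in $M_\varphi$ there is thus a constant $C_\alpha$ such that
\begin{equation}\label{poincare}
\Big|\int_M\la d\psi,\alpha\ra\Big|\leq C_\alpha\big\||\varphi|D\psi\big\|\qquad\text{for all }\psi\in\mathcal K.
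\end{equation}

We prove the first assertion. Let $f\in\mathcal E_\varphi$. Since $M_\varphi$ is connected and $\int f=0$, each component of $f$ is the divergence of a vector field with compact support in $M_\varphi$. By \eqref{poincare}, the linear form $\psi\mapsto\int\la\psi,f\ra$ is then bounded on $\mathcal K$ by a multiple of $\||\varphi|D\psi\|$. The Riesz theorem gives a unique $w_f$ in the $L^2$ closure of $|\varphi|D\mathcal K$ such that
$$\ell_f(\psi)=\int_M\la\psi,f\ra-\int_M\la D\psi,|\varphi|w_f\ra$$
vanishes for all $\psi\in\mathcal K$. The map $f\mapsto\ell_f$ is linear. It takes values in the space of linear forms on compactly supported sections which vanish on $\mathcal K$, and this space has dimension at most $4I$. So its kernel has codimension at most $4I$. For $f$ in the kernel, $\mu=|\varphi|w_f$ is a locally square integrable weak solution of $D\mu=f$ on all of $M$. It is smooth by elliptic regularity.

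For the second assertion, we use \eqref{cond} and \eqref{poincare} with $\varphi=1$ and with $\Sigma^+$ and $\Sigma^-$ exchanged. Suppose that $\mu\in\mathcal H$ satisfies the $4I$ conditions. Then so does $\zeta_r\mu$ for large $r$. Since $D(\zeta_r\mu)=\nabla\zeta_r\cdot\mu$, we get from \eqref{cutoff}, for any $\alpha$ with compact support in $M'$ and for large $r$,
$$\Big|\int_M\la d\mu,\alpha\ra\Big|^2\leq C_\alpha^2\int_M|\nabla\zeta_r|^2|\mu|^2\leq CC_\alpha^2\int_{M\setminus\Omega_r}\frac{|\mu|^2}{1+|F|^2}.$$
The right-hand side tends to $0$. Hence $d\mu=0$ on the dense set $M'$, and $\mu$ is constant. By Lemma \ref{lemarea}, the only constant in $\mathcal H$ is $0$. Thus $\dim\mathcal H\leq4I$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm2}]
We may assume that $I=\Ind(F)$ is finite and, after a translation, that $F$ vanishes at the distinct points $p_1,\dots,p_m$. Choose disjoint discs $U_j\ni p_j$ with $U_j\setminus\{p_j\}\subset M_F$, and functions $\chi^j\in C^\infty_c(U_j)$ equal to $1$ near $p_j$. For $b=(b^1,\dots,b^m)\in\HH^m$, set
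$$\sigma^b=\sum_j\chi^jb^j\in\Gamma(\Sigma^+).$$
Then $D\sigma^b$ has compact support in $M_F$. Its integral is zero, because $D$ is self-adjoint and constant spinors are harmonic. So $D\sigma^b\in\mathcal E_F$.

By Proposition \ref{propdual}, for all $b$ in a subspace of dimension at least $4m-4I$, there is a smooth $\mu^b$ with $D\mu^b=D\sigma^b$ and $\int|\mu^b|^2|F|^{-2}<\infty$. The function $|F|^{-2}$ is not integrable near $p_j$, so $\mu^b(p_j)=0$. Therefore $\sigma^b-\mu^b$ belongs to $\mathcal H$ and takes the value $b^j$ at $p_j$. We conclude that
$$4m-4I\leq\dim\mathcal H\leq4I.\qedhere$$
\end{proof}

\section{Proof of Lemma \ref{lemkey}}\label{secpf}
We begin with a pointwise identity.
\begin{lem}\label{lemalg}
Let $y=(y_1,y_2)$ and $z=(z_1,z_2)$ be pairs of vectors at a point of $M$. Then
$$\sum_i\la y_i,z_i\ra-\la h(y),h(z)\ra=\la Ny_1,z_2\ra-\la Ny_2,z_1\ra+O\big(|y_1-y_2R|\,|z|\big),$$
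with an absolute constant in the last term.
\end{lem}
\begin{proof}
By bilinearity it is enough to prove equality when $y_1=y_2R$. In this case
$$\la y_2,e_2\ra=\la y_2R,e_2R\ra=-\la y_1,e_1\ra\qquad\text{and}\qquad\la y_2,e_1\ra=\la y_2R,e_1R\ra=\la y_1,e_2\ra.$$
The matrix $(\la y_i,e_j\ra)$ is thus symmetric and trace-free, so $\la h(y),h(z)\ra=2\sum_i\la y_i^T,z_i\ra$. By \eqref{reflection}, the left-hand side equals $\sum_i\la Ny_iR,z_i\ra$. It remains to use $y_1R=-y_2$ and $y_2R=y_1$.
\end{proof}

Let $U\subset M_\varphi$ be a disc with conformal coordinates, and let $(e_1,e_2)$ be the normalized coordinate frame.
\begin{lem}\label{lemjacobi}
Let $Z$ be a vector field with compact support in $U$, and let $a$ be a unit quaternion. Then
$$Q(\varphi a\bar\psi,Z)=2\int_U\big\la N_1\,(\varphi a\bar\psi_2)^T,Z\big\ra+O\big(\big\||\varphi|D\psi\big\|\big),$$
with a constant independent of $\psi$.
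\end{lem}
\begin{proof}
Set $\lambda=a\bar\psi$ and $y_i=\varphi\lambda_i$, so that $(\varphi\lambda)_i=\varphi_i\lambda+y_i$. From $\overline{D\psi}\,e_1=\bar\psi_1-\bar\psi_2R$ we get
\begin{equation}\label{error}
|y_1-y_2R|=|\varphi||D\psi|.
\end{equation}
By \eqref{hzero}, $h(\varphi_1\lambda,\varphi_2\lambda)=0$. Hence, by \eqref{Q} and Lemma \ref{lemalg}, $Q(\varphi\lambda,Z)$ is equal, up to an error of the allowed size, to
$$\int_U\la\varphi_1\lambda,Z_1\ra+\la\varphi_2\lambda,Z_2\ra+\la N\varphi\lambda_1,Z_2\ra-\la N\varphi\lambda_2,Z_1\ra.$$
This integral is conformally invariant, so we may integrate by parts in the flat coordinates. As $\Delta\varphi=0$, we obtain
$$\int_U\big\la-\varphi_1\lambda_1-\varphi_2\lambda_2-(N\varphi)_2\lambda_1+(N\varphi)_1\lambda_2,\ Z\big\ra.$$
For both choices of $\varphi$ we have $N\varphi_1=\varphi_2$ and $N\varphi_2=-\varphi_1$, and so the terms containing a derivative of $\varphi$ cancel. By \eqref{CR} and \eqref{reflection}, the remaining terms are
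$$N_1y_2-N_2y_1=N_1(y_2-Ny_1)=2N_1\,y_2^T-N_1N(y_1-y_2R).$$
We conclude by using \eqref{error} again.
\end{proof}

Now let $\beta:U\to\HH$ be smooth with compact support. Neither $\varphi$ nor $N_1$ vanishes on $U$, the latter by \eqref{CR}. So we can define
$$Z^a=\frac{\la a,\varphi^{-1}e_1\beta\ra}{2|N_1|^2}\,N_1e_1.$$
Then
$$2\sum_a\big\la N_1(\varphi a\bar\psi_2)^T,Z^a\big\ra=\sum_a\la a,\varphi^{-1}e_1\beta\ra\la a,\bar\varphi e_1\psi_2\ra=\la\varphi^{-1}e_1\beta,\bar\varphi e_1\psi_2\ra=\la\beta,\psi_2\ra.$$
Together with Lemma \ref{lemjacobi}, this proves Lemma \ref{lemkey} for the form given by $\alpha(e_1)=0$ and $\alpha(e_2)=\beta$. Rotating the coordinates by a right angle, we obtain it for the forms supported in $U$ with $\alpha(e_2)=0$. By a partition of unity, any $\alpha$ is a finite sum of forms of these two types. \qed

\section{Weierstrass representation and surfaces of finite index}
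A surface has \emph{finite topology} if it is diffeomorphic to a closed surface minus finitely many points.

\begin{thm}\label{thm3}
Let $F:M\to\R^4$ be a complete minimal immersion of a connected surface of finite topology. Then $F$ has finite index if and only if it is holomorphic or has finite total curvature.
\end{thm}

We use the quaternionic $1$-form which gives the representation formula of \cite{BLR}, here for spinors of arbitrary length.

\begin{lem}\label{lemxi}
If $\mu\in\Gamma(\Sigma^+)$ and $\psi\in\Gamma(\Sigma^-)$ are harmonic on an open subset of $M$, then $\xi=\bar\mu\,dF\,\psi$ is closed and coclosed there.
\end{lem}
\begin{proof}
In conformal coordinates, the Dirac equations read
$$\bar\mu_xF_x+\bar\mu_yF_y=0\qquad\text{and}\qquad F_x\psi_x+F_y\psi_y=0.$$
With $\Delta F=0$, they show that $\xi$ is coclosed. Multiplying the first by $R$ on the right and the second by $N$ on the left, we get $d\bar\mu\wedge dF=0$ and $dF\wedge d\psi=0$. So $\xi$ is closed.
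\end{proof}
In particular $\bar\mu\,dF$ and $dF\,\psi$ are harmonic forms, and harmonic spinors are real analytic.

\begin{proof}[Proof of Theorem \ref{thm3}]
Holomorphic curves have index zero. If the total curvature is finite, then by Chern and Osserman \cite{CO} the surface, or its oriented double cover, is conformally a closed surface minus finitely many points, and the Gauss map extends holomorphically to these points. Denoting by $B$ the second fundamental form, we have $Q(Y)\geq\int|dY|^2-2|B|^2|Y|^2$ for normal fields $Y$. The right-hand side extends to a quadratic form with smooth coefficients on the closed surface, so the index is finite.

Conversely, suppose that $F$ has finite index and is not holomorphic. Let $U$ be a disc which is relatively compact in a concentric conformal coordinate disc $U'\subset M'$. By Proposition \ref{propdual} with $\varphi=1$, the equation $D\mu=f$ has a solution $\mu\in L^2(M)$ for all $f$ in a subspace of finite codimension of $C_c^\infty(U,\HH)$. If $\mu$ vanishes outside $\overline U$, then $f$ is orthogonal to all the harmonic sections of $\Sigma^-$ over $U'$. These form an infinite-dimensional space: by \eqref{CR}, they include $u+vR$ for every holomorphic function $u+iv$. So we can choose $f$ for which $\mu$ does not vanish identically on the connected set $M\setminus\overline U$. The same argument applies with the signs exchanged. We obtain square integrable harmonic spinors $\mu\in\Gamma(\Sigma^+)$ and $\psi\in\Gamma(\Sigma^-)$ on $M\setminus\overline U$, each of which is non-zero on a dense open subset.

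An end of $M$ has a neighbourhood disjoint from $\overline U$ which is conformal to $\{1<|z|<r_0\}$, where $r_0\leq\infty$ and the end corresponds to $|z|\to r_0$. By Lemma \ref{lemxi}, the form $\bar\mu\,dF\,\psi$ is there the real part of a non-zero $\C^4$-valued holomorphic form $\omega$. The norm of $\omega$ is a constant multiple of $|\mu||\psi|$, so it is integrable. Suppose that $r_0<\infty$ and fix $r_1\in(1,r_0)$. For every $n\in\mathbb Z$ the function $z^n$ is bounded, and for large $r$ Stokes' formula gives
$$\Big|\int_{|z|=r_1}z^n\omega\Big|=\Big|\int_{|z|>r_1}d\zeta_r\wedge z^n\omega\Big|\leq\frac{C_n}r\,\|\mu\|\,\|\psi\|.$$
So all the Laurent coefficients of $\omega$ vanish, a contradiction. Hence the end is a punctured disc, with coordinate $w=1/z$.

The harmonic form $\eta=dF\,\psi$ is square integrable, and this is a conformally invariant property. Thus $\eta=\pre(w^k\gamma(w)\,dw)$, where $k\geq0$ and $\gamma$ is holomorphic at $0$ with $\gamma(0)\neq0$. The relation $\eta(e_2)=N\eta(e_1)$ means that $N\gamma=i\gamma$, left multiplication by $N$ being extended $\C$-linearly to $\C^4$. Hence $|\pre\gamma|=|\operatorname{Im}\gamma|\neq0$ near $0$, and
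$$N=-(\operatorname{Im}\gamma)(\pre\gamma)^{-1}$$
extends smoothly to the puncture. Using $\bar\mu\,dF$, we see that $R$ extends as well. By \eqref{reflection}, the Gauss map is then smooth across each of the finitely many punctures. So it has finite energy, that is, the total curvature is finite.
\end{proof}

\begin{rem}
We do not know whether a complete non-holomorphic minimal surface of finite index in $\R^4$ can have infinite topology.
\end{rem}

\section{Surfaces in $S^4$ and $\R^5$}
By a theorem of J. Simons \cite{Si}, no closed minimal surface in a round sphere is stable. In dimension four, compactness is not needed.

\begin{thm}\label{thm4}
There is no complete stable minimal surface immersed in $S^4$.
\end{thm}
\begin{proof}
Suppose that $F:M\to S^4$ is one, and let $x\in S^4$. A Killing spinor has constant length and may be prescribed at one point. We choose $\Phi$ with $\Phi^+(x)=0$ and $|\Phi|^2=2$. Then $\rho''=1-\rho$ along geodesics, so $\rho=1-\la F,x\ra$ on $M$. By stability and Proposition \ref{propsum},
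\begin{equation}\label{sphere}
2\int_M\rho|\psi|^2\leq\int_M\rho|D\psi|^2
\end{equation}
for all compactly supported half-spinor fields $\psi$, of either sign. Adding the inequalities for $x$ and $-x$, we get $2\|\psi\|^2\leq\|D\psi\|^2$. We apply this to $\zeta_r\mu$, with the cutoff functions of Section \ref{secgauss}, and find that every square integrable harmonic spinor $\mu$ is zero.

Now take $x=F(p)$ for some $p\in M$. On a small disc about $p$, the function $\sqrt\rho$ is comparable to the distance to $p$. Choose $\sigma\in\Gamma(\Sigma^+)$ supported in this disc, with $\sigma(p)\neq0$ and $\nablat\sigma(p)=0$. Then $D\sigma/\sqrt\rho$ is bounded, and \eqref{sphere} gives
$$\Big|\int_M\la\psi,D\sigma\ra\Big|\leq C\|\sqrt\rho\,D\psi\|$$
for all compactly supported $\psi\in\Gamma(\Sigma^-)$. By the Riesz theorem there is $w\in L^2$ with $D(\sqrt\rho\,w)=D\sigma$. The spinor $\sqrt\rho\,w$ is smooth, and it vanishes at $p$ because $1/\rho$ is not integrable there. So $\sigma-\sqrt\rho\,w$ is a non-zero square integrable harmonic spinor, a contradiction.
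\end{proof}

We finally show that Theorem \ref{thm1} fails in every higher dimension. Let $\DD\subset\C$ be the open unit disc.

\begin{lem}\label{lemf}
There is a holomorphic function $f:\DD\to\C$ such that $\int|f'||dz|=\infty$ along every divergent path.
\end{lem}
\begin{proof}
Fix numbers $0=s_0<t_1<r_1<s_1<t_2<r_2<s_2<\cdots$ tending to $1$. Choose inductively integers $n_k$ so large that
$$\Big(\frac{s_{k-1}}{t_k}\Big)^{n_k}\leq2^{-k}\qquad\text{and}\qquad\Big(\frac{r_k}{t_k}\Big)^{n_k}\geq\frac1{s_k-r_k}+1+\sum_{j<k}t_j^{-n_j}.$$
The series $\sum_k(z/t_k)^{n_k}$ converges locally uniformly on $\DD$; let $f$ be a primitive of its sum. On the annulus $r_k\leq|z|\leq s_k$ we have $|f'|\geq(s_k-r_k)^{-1}$. A divergent path crosses all but finitely many of these annuli.
\end{proof}

\begin{thm}\label{thm5}
For every $n\geq5$ there is a complete stable minimal embedding of $\DD$ in $\R^n$ which is not holomorphic for any orthogonal complex structure on any affine subspace.
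\end{thm}
\begin{proof}
Stability is preserved by the inclusion $\R^5\subset\R^n$, so we take $n=5$. Let $G:\DD\to\R^3$ be a conformal parametrization of a non-planar minimal graph. It is an embedding, and it is stable. With $f$ as in Lemma \ref{lemf}, set
$$F=(G,f):\DD\longrightarrow\R^3\times\C.$$
This is a conformal harmonic embedding, and it is complete.

In the coordinate $z$, formula \eqref{Q} becomes
$$Q_F(Y)=\int_\DD\Big(4|Y_z|^2-8\,\frac{|(F_z,Y_z)|^2}{|F_z|^2}\Big)dx\,dy,$$
where $(\cdot,\cdot)$ is the complex bilinear scalar product. Write $Y=(V,u)$, with $V:\DD\to\R^3$ and $u:\DD\to\C$ compactly supported. Then
$$|Y_z|^2=|V_z|^2+\tfrac12\big(|u_z|^2+|u_{\bar z}|^2\big),\qquad|F_z|^2=|G_z|^2+\tfrac12|f'|^2,$$
and $(F_z,Y_z)=(G_z,V_z)+\frac12f'\,\overline{u_{\bar z}}$. By the Cauchy--Schwarz inequality,
$$\frac{|(F_z,Y_z)|^2}{|F_z|^2}\leq\frac{|(G_z,V_z)|^2}{|G_z|^2}+\tfrac12|u_{\bar z}|^2.$$
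Therefore
$$Q_F(Y)\geq Q_G(V)+2\int_\DD\big(|u_z|^2-|u_{\bar z}|^2\big)dx\,dy=Q_G(V)\geq0,$$
and $F$ is stable.

For a holomorphic curve, $F_z$ takes its values in a fixed isotropic subspace, so $(F_{zz},F_{zz})=0$. Here $(F_{zz},F_{zz})=(G_{zz},G_{zz})$ is the square of the Hopf differential of $G$, which does not vanish identically.
\end{proof}

\begin{rem}
Lemma \ref{lemf} also shows that Theorem \ref{thm1} does not extend to arbitrary branched immersions. The Weierstrass data $(z,f'dz)$ on $\DD$ define a complete, non-planar, branched minimal surface in $\R^3$. It is stable because its Gauss image lies in a hemisphere.
\end{rem}

\end{document}
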